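# Uniqueness of the center foliation for partially hyperbolic diffeomorphisms of 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the center bundle of a dynamically coherent partially hyperbolic diffeomorphism of a closed 3-manifold is tangent to only one foliation. This answers, in dimension three, a question of Rodriguez Hertz, Rodriguez Hertz and Ures. The center bundle is in fact uniquely integrable away from the closed surfaces tangent to the center stable or center unstable bundle. No recurrence is assumed. The appendix treats manifolds with solvable fundamental group.

## 1. Introduction

Let $M$ be a closed manifold. A $C^1$ diffeomorphism $f:M\to M$ is *partially hyperbolic* when $Df$ preserves a continuous splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles and, for some $k>0$, all unit vectors $v^s,v^c,v^u$ in these bundles at a common point satisfy
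$$\|Df^kv^s\|<\|Df^kv^c\|<\|Df^kv^u\|\qquad\text{and}\qquad\|Df^kv^s\|<1<\|Df^kv^u\|.$$
It is *dynamically coherent* when it preserves foliations $\mathcal F^{cs}$ and $\mathcal F^{cu}$ tangent to $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$. Their intersection $\mathcal F^c$ is then an invariant foliation tangent to $E^c$.

Stability and classification results for these maps are formulated in terms of $\mathcal F^c$ (see [HPS]), so one wants to know that $f$ determines it. The theory of differential equations does not settle this, since a Hölder line field can be tangent to uncountably many foliations [BF]. Moreover, Rodriguez Hertz, Rodriguez Hertz and Ures found a dynamically coherent example on $\mathbb T^3$ in which some curves tangent to $E^c$ cross the leaves of $\mathcal F^c$. They asked whether a dynamically coherent diffeomorphism has a unique invariant foliation tangent to $E^c$ [HHU, Question 1.3].

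We show that in dimension three the answer is yes, even among foliations which are not invariant.

**Theorem A.** *Let $f$ be a dynamically coherent partially hyperbolic diffeomorphism of a closed 3-manifold. Then $\mathcal F^c$ is the only foliation tangent to $E^c$.*

In the example of [HHU], uniqueness of center curves fails along a torus tangent to $E^{cu}$. Theorem A will follow from the fact that it cannot fail in any other way.

**Theorem B.** *Let $f$ be as in Theorem A, and let $\mathcal T$ be the union of the closed surfaces tangent to $E^{cs}$ or to $E^{cu}$. Every curve tangent to $E^c$ and disjoint from $\mathcal T$ lies in a leaf of $\mathcal F^c$.*

The set $\mathcal T$ is empty unless $\pi_1(M)$ is virtually solvable [HP3]. On all other 3-manifolds, dynamical coherence therefore implies that $E^c$ is uniquely integrable.

Uniqueness results for invariant foliations were known on $\mathbb T^3$ in the absence of such tori [Po], on nilmanifolds [HP1], for discretized Anosov flows [Ma], and on hyperbolic manifolds [FP1]. The closest result is due to Fenley and Potrie [FP2, §9]. They prove uniqueness of invariant branching foliations for chain transitive diffeomorphisms when $\pi_1(M)$ has exponential growth. Together with [BFP, §10], this gives Theorem B for those maps. They also announce a classification without chain transitivity, joint with Hammerlindl, which we do not use.

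As in [BFP, §10], we compare $\mathcal F^{cs}$ and $\mathcal F^{cu}$ with the extremal branching foliations of Burago and Ivanov. We rely on the results of [FP2] about transverse foliations, stated below as Theorem 2.6. In that paper, chain transitivity makes the foliations minimal and their leaves Gromov hyperbolic. Without it there can be exceptional minimal sets, and the new work lies in controlling them.

In Section 3 we trap a loop in a boundary leaf of such a set and show that its iterates produce a closed center leaf. In Section 4 this excludes transverse invariant measures. In Section 5 we exclude the remaining obstruction left open by [FP2], the bubble leaves.

## 2. Some preliminaries

Both theorems can be checked on a l/ift of an iterate of $f$ to a finite regular cover. We therefore make these standing assumptions:

- $M$ is a closed 3-manifold, and $f$ preserves foliations $\mathcal F^{cs}$ and $\mathcal F^{cu}$.
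- The three bundles are oriented and $Df$ preserves their orientations. The map $f$ at least doubles unstable lengths and at least halves stable lengths.
- Either $M$ contains an embedded torus tangent to $E^{cs}$ or $E^{cu}$, or no finite cover of $M$ does. We call the latter the *torus-free case*.

We pass to further iterates when convenient. Every statement about $E^{cs}$ has a counterpart for $E^{cu}$, obtained by inverting $f$. A *center curve* is any curve tangent to $E^c$. It is *positive* if it follows the orientation.

A *$cs$-branching foliation* $\mathcal W$ is a family of complete immersed surfaces tangent to $E^{cs}$, called leaves. The leaves cover $M$ and do not topologically cross, and the family is closed under limits. The foliation $\mathcal F^{cs}$ is an example. The orientation of $E^u$ gives a meaning to *above* and *below*. We use the following facts from [BI] and [BBI]; see also [BFFP2, §3] and [BFP, §3].

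**Theorem 2.1.** *Let $\mathcal W$ be an invariant $cs$-branching foliation.*

1. *There is an approximating foliation transverse to $E^u$, together with a map close to the identity which sends its leaves onto those of $\mathcal W$ by local diffeomorphisms. In the universal cover $\widetilde M$, this induces a bijection between the leaves.*
2. *The space $\widetilde M$ is contractible. Lifted leaves are properly embedded planes saturated by stable leaves, and each meets an unstable leaf at most once.*
3. *There is $C>0$ such that the length of any unstable arc in $\widetilde M$ is at most $C$ times the volume of its 1-neighborhood.*

The leaf space, minimal sets, holonomy and transverse measures of $\mathcal W$ are those of the approximating foliation.

In the torus-free case $\mathcal W$ has no compact leaves. Such a leaf would be a torus with separable fundamental group [LN], so it would embed in a finite cover. A foliation without compact leaves has finitely many minimal sets. Either it is minimal or all of them are exceptional, and the support of any transverse invariant measure is a union of minimal sets [HH].

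The construction of Burago and Ivanov starts from the highest, or the lowest, local surfaces leaving a point in the positive center direction. This yields the following statement; see [BFP, Appendix A and the proof of Proposition 10.6].

**Theorem 2.2 ([BI]).** *There are invariant $cs$-branching foliations $\mathcal W^{cs}_+$ and $\mathcal W^{cs}_-$ and a constant $\varepsilon>0$ with the following property. A positive center arc of length at most $\varepsilon$ starting at $x\in\widetilde M$ lies weakly below the highest leaf of $\mathcal W^{cs}_+$ through $x$, and weakly above the lowest leaf of $\mathcal W^{cs}_-$ through $x$.*

**Corollary 2.3.** *Suppose that, in an open set, the leaves of $\mathcal W^{cs}_\pm$ agree locally with those of $\mathcal F^{cs}$, and the leaves of $\mathcal W^{cu}_\pm$ with those of $\mathcal F^{cu}$. Then every center curve in that set lies in a leaf of $\mathcal F^c$.*

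Several of our contradictions come from the comparison of length and volume in [BBI], in this form.

**Lemma 2.4.** *Let $g$ be a lift of a positive iterate of $f$ which commutes with a deck transformation $\delta$, possibly trivial. No nondegenerate unstable arc has a relatively compact forward $g$-orbit in $\widetilde M/\langle\delta\rangle$.*

*Proof.* Suppose that $g^n(J)\subset\bigcup_i\delta^iK$ for all $n\ge0$, with $K$ compact. The set $g(K)$ meets only finitely many $\delta^iK$. Hence $g^n(J)$ is covered by $O(n)$ of these translates, and its 1-neighborhood has volume $O(n)$. Its length grows exponentially, against Theorem 2.1(3). ∎

We often apply the Poincaré–Bendixson theorem to a foliation by curves of an open cylinder: each ray either tends to an end or accumulates on a closed leaf. The stable foliation has no closed leaves, which gives the following.

**Lemma 2.5.** *In a cylinder leaf tangent to $E^{cs}$, the oriented stable foliation crosses all its simple closed transversals towards the same end. In particular, any two positive simple closed center curves in the cylinder are freely homotopic as oriented curves.*

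*Proof.* Closed transversals are essential, since the foliation has no singularities. Suppose two are crossed towards opposite ends. The intersection of their closed forward sides is then compact, and so is the intersection of their closed backward sides. At least one of these sets is nonempty. It contains a stable ray, and hence a closed stable leaf. ∎

Now consider invariant branching foliations $\mathcal W^{cs}$ and $\mathcal W^{cu}$. Their *center leaves* are the components of the intersections of their lifted leaves. These correspond to the leaves of the intersection of the approximating foliations, so the Poincaré–Bendixson theorem applies to them too.

The pair is in *good position* if the approximating foliations are the two weak foliations of a topological Anosov flow. A Gromov hyperbolic leaf is a *bubble leaf* if all rays of all center leaves in its lift converge to a single ideal point.

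The stabilizer of a lifted bubble leaf fixes that point, so it is trivial or infinite cyclic. Thus a bubble leaf is a plane or a cylinder. It contains no closed center leaf, since the lift of one would have two distinct ideal points.

**Theorem 2.6 ([FP2]).** *Suppose that $\pi_1(M)$ is not virtually solvable.*

1. *Let $\mathcal W^{cs}$ and $\mathcal W^{cu}$ be invariant branching foliations with Gromov hyperbolic leaves which are not in good position. Then each contains a minimal set of bubble leaves, and they are not both minimal.*
2. *Two invariant $cs$-branching foliations which are in good position with the same invariant $\mathcal W^{cu}$ are equal.*

Item (1) is the trichotomy of [FP2, Theorem B] applied to the approximating foliations. Its first alternative, a generalized Reeb surface, is excluded for partially hyperbolic diffeomorphisms in [FP2, §4]. Its quasigeodesic alternative gives good position by [BFP, Theorem D]. Its bubble alternative forces a suspension manifold when both foliations are minimal. Item (2) is proved in [FP2, §9].

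## 3. Finding closed center leaves

In this section $\mathcal W$ is an invariant $cs$-branching foliation without compact leaves, and $\Lambda$ is an exceptional minimal set. After taking an iterate, $\Lambda$ is invariant.

Call a lifted leaf $L$ of $\Lambda$ a *boundary leaf* if it is isolated from above among the lifted leaves of $\Lambda$. For $x\in L$, let $N(x)$ be the first leaf of $\Lambda$ above $L$ which meets the closed positive unstable ray from $x$. Let $\ell(x)$ be the length of the unstable arc from $x$ to $N(x)$. We allow $\ell(x)=0$, since leaves may touch, and we put $\ell(x)=\infty$ if there is no such leaf.

The function $\ell:L\to[0,\infty]$ is continuous, and $N$ is locally constant where it is defined. Also
$$\ell(f(x))\ge 2\ell(x).\tag{3.1}$$
In a foliation chart, only finitely many complementary intervals of $\Lambda$ exceed a given width. So, modulo deck transformations, each set $\{\ell\ge\eta\}$ with $\eta>0$ is a compact subset of a finite union of boundary leaves.

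In particular $\ell$ tends to zero at every end of the projection of $L$. When that projection is a plane or a cylinder, $N$ is constant over a neighborhood of each end. We say that the end *faces* this leaf.

**Proposition 3.1.** *Suppose that all leaves of $\Lambda$ are planes or cylinders. Then there are a boundary leaf $L$ with infinite cyclic stabilizer $\langle\delta\rangle$, and a lift $g$ of a positive iterate of $f$, such that:*

1. *$g$ preserves $L$, commutes with $\delta$, and preserves each end of $L/\langle\delta\rangle$;*
2. *the two ends face different leaves of $\widetilde M$;*
3. *the foliation induced by $\mathcal F^{cu}$ on $L/\langle\delta\rangle$ has a closed leaf.*

The first two items come from a volume argument of the kind used in [BFFP1, §3].

*Proof.* The function $\ell$ does not vanish identically on a boundary leaf. Otherwise $N$ would be constant, and two distinct leaves would coincide. By (3.1), all large iterates of a boundary leaf therefore meet $\{\ell>1\}$. Only finitely many leaves of $M$ do so, and hence one of them is periodic.

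Let $L$ be a lift of that leaf, and let $\delta$ generate its stabilizer; for now $\delta$ may be trivial. Choose $g$ as in (1). We work in $\widehat M=\widetilde M/\langle\delta\rangle$ and write $\widehat L=L/\langle\delta\rangle$. The set
$$O=\{x\in\widehat L:\ell(x)>1\}$$
is nonempty, open and relatively compact, and $g(O)\subset O$.

Suppose that all ends of $\widehat L$ face the same leaf $L_2$. This includes the case in which $\widehat L$ is a plane. Choose a compact disc or essential annulus $X\subset\widehat L$ containing $\overline O$ in its interior. Let $P$ be the union of the unstable arcs from $\widehat L\setminus\operatorname{int}X$ to $\widehat L_2$. Let $G$ be the set of points outside $P$ which lie strictly between $\widehat L$ and $\widehat L_2$.

Unstable holonomy embeds $\widehat L\setminus\operatorname{int}X$ properly in $\widehat L_2$, so its image contains a neighborhood of every end. The frontier of $G$ is therefore contained in the union of $X$, a compact part of $\widehat L_2$, and the arcs over $\partial X$. In particular it is compact.

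Since $H_2(\widehat M)=0$, the manifold $\widehat M$ has one end. The complement of $G$ is not relatively compact, so $G$ is. Now take a short unstable arc just above a point of $O$. All its forward iterates lie in $G$, contradicting Lemma 2.4. Thus $\widehat L$ is a cylinder and (2) holds.

Since $N$ is locally constant off $O$, no component of $\widehat L\setminus O$ contains both ends. Hence $O$ contains an essential loop $\alpha$. Write $\mathcal C$ for the foliation induced by $\mathcal F^{cu}$ on $\widehat L$. We can take $\alpha$ to be a finite concatenation of stable arcs and arcs of $\mathcal C$.

Suppose that $\mathcal C$ has no closed leaf. By Poincaré–Bendixson, the arcs of $\mathcal C$ contained in $\overline O$ then have bounded length. So the center arcs of $g^n(\alpha)$ have bounded length, while its stable arcs shrink to points.

A subsequence of the loops $g^n(\alpha)$ therefore converges uniformly to an essential loop made of finitely many arcs of $\mathcal C$. This loop lies in a single leaf of $\mathcal C$, and that leaf must be closed. This proves (3). ∎

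*Remark 3.2.* The last step needs $\mathcal F^{cu}$ to be a true foliation. If center leaves could merge, the limit loop could change direction at a cusp. On the other hand, $\mathcal W$ is allowed to branch, so the proposition applies to $\mathcal W^{cs}_\pm$.

## 4. Ruling out transverse measures

In Sections 4 and 5 we assume that $\pi_1(M)$ is not virtually solvable. In particular we are in the torus-free case.

**Proposition 4.1.** *An invariant $cs$-branching foliation $\mathcal W$ has no transverse invariant measure. Consequently its leaves are Gromov hyperbolic.*

*Proof.* The second assertion follows from the first by Candel's uniformization theorem [Ca]. Suppose that there is such a measure. Every closed surface transverse to $E^u$ has trivial tangent bundle, so it is a union of tori.

If the measure has full support, Tischler's argument fibers $M$ over the circle with fibers transverse to $E^u$. Then $M$ is a torus bundle, contrary to our assumption. So some exceptional minimal set $\Lambda$ carries an invariant measure. The measure has full support in $\Lambda$, and the holonomy within $\Lambda$ is therefore trivial.

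**Claim 1.** *The leaves of $\Lambda$ are planes or cylinders.*

Let $Y$ be a compact connected subsurface of a leaf. As the holonomy is trivial, $\Lambda$ is fully carried by a branched surface transverse to $E^u$ which has a copy of $Y$ inside one sector. The measure gives a positive solution of the branch equations, so they also have a positive integer solution.

The corresponding closed surface is a union of tori and contains a copy of $Y$. Thus $\pi_1(Y)$ has abelian image in $\pi_1(M)$. The leaves are noncompact and $\pi_1$-injective, so the claim follows.

Take $L$, $\delta$ and $g$ from Proposition 3.1, and let $c$ be a closed center leaf in $\widehat L$. Choose an end of $\widehat L$, facing a leaf $L_2$. Then $g$ preserves $L_2$.

Use the flow of a smooth vector field close to $E^u$ to define tubular coordinates along $\widehat L$. Far out in the chosen end, $\widehat L_2$ is the graph of a nonnegative function tending to zero. Let $R\subset\widehat M$ be the closed region between $\widehat L$ and this graph.

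By minimality the end accumulates on $c$. Since the holonomy is trivial, it contains disjoint essential simple closed curves $c_1,c_2,\dots$ which leave every compact set and whose projections to $M$ converge to $c$ in the $C^1$ topology.

Let $A_j$ be the part of $R$ lying over $c_j$. It is an annulus, possibly pinched, whose width tends to zero. After discarding finitely many indices, every $A_j$ is transverse to $E^s$. By Lemma 2.5, the stable foliation crosses all of them in the same direction.

**Claim 2.** *No stable ray remains in a compact subset of $R$.*

Lift such a ray to $\widetilde M$. It is proper, and it lies in a leaf $L'$ of $\mathcal W$ between $L$ and $L_2$, these included. Translate it by $\delta^{k_n}$, with $k_n\to+\infty$ or $k_n\to-\infty$, so that it converges to a complete stable leaf.

The sequence $\delta^kL'$ is monotone and bounded in the leaf space. The limiting stable leaf therefore lies in a $\delta$-invariant leaf of $\mathcal W$, and projects into a compact part of the resulting cylinder. Poincaré–Bendixson gives a closed stable leaf, which is impossible. This proves the claim.

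Stable leaves cannot cross $L$ or $L_2$. By Claim 2, the stable leaf of every point of $R$ beyond $A_1$ thus crosses every $A_j$. The length needed to reach a given $A_j$ is bounded on compact sets.

Fix $j$ so large that $g(A_j)$ lies in $R$ beyond $A_1$. There is then $D>0$ such that each point of $g(A_j)$ is joined to $A_j$ by a stable arc of length at most $D$. Consequently $g^{n+1}(A_j)$ lies within distance $2^{-n}D$ of $g^n(A_j)$. Summing over $n$, the forward orbit of $A_j$ is relatively compact in $\widehat M$. The same follows for every compact subset of $R$ beyond $A_1$.

By Lemma 2.4, this part of $R$ contains no unstable arc. Hence $L$ and $L_2$ coincide over the chosen end. Both ends of $\widehat L$ contain closed transversals like the $c_j$, so every stable leaf of $\widehat L$ runs from one end to the other. As $L_2$ is saturated by stable leaves, it contains all of $L$. This is a contradiction. ∎

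## 5. Identifying the extremal branching foliations

We begin with the two given foliations.

**Proposition 5.1.** *The foliations $\mathcal F^{cs}$ and $\mathcal F^{cu}$ are in good position.*

*Proof.* Their leaves are Gromov hyperbolic by Proposition 4.1. If they were not in good position, Theorem 2.6 would give an exceptional minimal set of bubble leaves in one of them. Proposition 3.1, or its counterpart for $f^{-1}$, would then find a closed center leaf in a bubble leaf. ∎

So $\mathcal F^c$ is the orbit foliation of a topological Anosov flow. Orient $E^c$ so that $\mathcal F^{cs}$ is its weak stable foliation, and construct the extremal branching foliations with this orientation.

We recall two standard facts about such flows.

- In a lifted weak stable leaf, the orbits are quasigeodesics which are forward asymptotic to one ideal point $\xi$. Their backward endpoints identify the space of orbits with the ideal circle minus $\xi$.
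- A nontrivial deck transformation preserving such a leaf preserves exactly one orbit in it. The leaf is an isolated fixed point in the leaf space. It is attracting or repelling according to the direction in which that orbit is translated.

**Proposition 5.2.** *We have $\mathcal W^{cu}_\pm=\mathcal F^{cu}$ and $\mathcal W^{cs}_\pm=\mathcal F^{cs}$.*

*Proof.* We treat $\mathcal W=\mathcal W^{cu}_+$. To distinguish the center leaves of the pair $(\mathcal F^{cs},\mathcal W)$ from the orbits, we call them *traces*. In each lifted leaf of $\mathcal F^{cs}$, choose a coordinate $s\in\mathbb R$ on the space of orbits which increases in the direction of $E^s$.

**Claim 1.** *The coordinate $s$ is nondecreasing along positive traces.*

Otherwise there is an arbitrarily short positive arc of a trace, from $x$ to $y$, with $s(y)<s(x)$. Let $U$ be the leaf of $\mathcal W$ defining this trace. An orbit with an intermediate value of $s$ passes strictly below $U$ near $x$, and then strictly above $U$ near $y$. The highest leaf of $\mathcal W$ through a point strictly below $U$ lies weakly below $U$. So this contradicts Theorem 2.2.

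Monotonicity is the only extremal property used below. For $\mathcal W^{cu}_-$ it holds after reversing $s$. For $\mathcal W^{cs}_\pm$ one inverts $f$, reverses the flow, and chooses the direction of $s$ accordingly. The same proof therefore covers all four cases.

By Proposition 5.1 and Theorem 2.6(2), it is enough to show that $(\mathcal F^{cs},\mathcal W)$ is in good position. Suppose it is not. By Proposition 4.1 and Theorem 2.6(1), both members of the pair contain a minimal set of bubble leaves.

Since $\mathcal F^{cs}$ is a true foliation, the counterpart of Proposition 3.1 shows that the minimal set in $\mathcal W$ is not exceptional. Hence $\mathcal W$ is minimal, and so $\mathcal F^{cs}$ is not. Thus $\mathcal F^{cs}$ has an exceptional minimal set $\Lambda$ whose leaves are bubble leaves for the traces.

Let $L$ be the boundary leaf of $\Lambda$ given by Proposition 3.1, and let $\gamma\subset L$ be its invariant orbit. Choose the generator $\delta$ to translate $\gamma$ forward, and normalize $s(\gamma)=0$. Let $E$ be a small neighborhood of the end of $\widehat L$ on the side $s>0$.

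**Claim 2.** *The positive ray of every trace in $\widehat L$ tends to the end $E$, and its negative ray tends to the other end.*

The common ideal point of the traces in $L$ must be $\xi$. Otherwise $s$ would have one and the same finite limit along all their rays. By Claim 1 it would then be constant on $L$.

A ray which converges to $\xi$ with $s$ bounded lies between two forward asymptotic orbits, so it stays at bounded distance from $\gamma$. This cannot happen for a trace, because $\widehat L$ contains no closed trace. So $s$ runs from $-\infty$ to $+\infty$ along each trace. Every ray tends to an end of $\widehat L$, and the claim follows.

Let $L_2$ be the leaf faced by $E$. The interval of leaves $[L,L_2]$ is $\delta$-invariant. Let $L'$ be the first fixed leaf after $L$ in this interval, and let $\gamma'$ be its invariant orbit. Of two consecutive fixed points, one is attracting and the other is repelling. Therefore $\delta$ translates $\gamma'$ *backward*. Let $s'$ be the orbit coordinate in $L'$, with $s'(\gamma')=0$.

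The short unstable arcs from $E$ to $\widehat L_2$ cross $\widehat L'$. They define a homeomorphism from $E$ onto a neighborhood $E'$ of an end of $\widehat L'$. Leaves of $\mathcal W$ are saturated by unstable leaves, so this homeomorphism takes positive traces to positive traces.

It also preserves the orientation of the leaves and the class $\delta$. Hence $E$ and $E'$ lie on the same side of a loop oriented by $\delta$. Since $\gamma'$ runs opposite to $\delta$, the end $E'$ lies on the side $s'<0$.

Take a trace through a point of $E'$, and let $r$ be a lift of its negative ray. By Claim 1, there is $\eta>0$ such that
$$s'\le-\eta\quad\text{along } r.\tag{5.1}$$
So $r$ does not tend to the end on the side $s'>0$. Nor does it tend to $E'$, because pulling it back to $E$ would contradict Claim 2. It must therefore spiral onto a closed trace $c$ in $\widehat L'$.

In particular $r$ stays at bounded distance from $\gamma'$ and converges to one of its ideal points. Convergence to the backward one would force $s'\to0$, against (5.1). So the *negative* ray $r$ travels in the *forward* direction of $\gamma'$.

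It follows that $c$ and the projection of $\gamma'$ are oppositely oriented closed center curves in $\widehat L'$. This contradicts Lemma 2.5. ∎

## 6. Proof of Theorems A and B

When tori are present we use the description of Hammerlindl and Potrie [HP3, Theorem 1.1, §2 and §4]. Its last item is due to Pujals and Sambarino.

**Theorem 6.1 ([HP3]).** *Suppose that $M$ contains an embedded torus tangent to $E^{cs}$ or $E^{cu}$. Then $\mathcal T$ is a finite disjoint union of tori, which cut $M$ into copies of $\mathbb T^2\times[0,1]$. On each lifted piece $\Omega$ there is a continuous map $H=(H^u,H^s):\Omega\to\mathbb R^2$ with the following properties.*

1. *For any invariant $cs$-branching foliation, two interior points of $\Omega$ lie on a common leaf exactly when $H^u$ takes the same value at them. The same holds for $cu$-branching foliations and $H^s$.*
2. *Each fiber of $H$ is a compact center segment, which meets each boundary component of $\Omega$ in a connected set.*
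3. *The restriction of $E^c$ to each torus of $\mathcal T$ is uniquely integrable within that torus.*

*Proof of Theorem B.* We check the hypothesis of Corollary 2.3 on $M\setminus\mathcal T$. If there are tori, it follows from Theorem 6.1(1). In the torus-free case it follows from Proposition 5.2 when $\pi_1(M)$ is not virtually solvable, and from Proposition A.1 when it is.

Finally, the tori in our regular cover are disjoint and are permuted by its deck group. They therefore project to closed surfaces in the original manifold, and the conclusion descends. ∎

*Proof of Theorem A.* By Theorem B we may assume that $\mathcal T$ is nonempty.

We first note that no sufficiently short center arc has its endpoints in $\mathcal T$ and its interior outside $\mathcal T$. A lift of such an arc would have both endpoints in one boundary component of some $\Omega$. By Theorem B and Theorem 6.1(1), the arc would lie in a fiber of $H$. This contradicts Theorem 6.1(2).

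So a positive center curve starting on $\mathcal T$ either stays in $\mathcal T$ for a while, or lies outside $\mathcal T$ at all small positive times.

Let $\mathcal G\ne\mathcal F^c$ be a foliation tangent to $E^c$. There is then a point $x$ from which the positive rays of the two foliations share no initial arc. Theorem B gives $x\in\mathcal T$. By Theorem 6.1(3), the two rays cannot both stay in $\mathcal T$ for a while.

One of them, say $\beta$, therefore satisfies $\beta((0,\eta))\cap\mathcal T=\emptyset$ for some $\eta>0$. By Theorem B, this open arc lies in a leaf of each foliation. Both of these leaves are complete, so both contain its endpoint $x$. The two rays thus share the arc $\beta([0,\eta))$, a contradiction. ∎

## 7. Consequences and further remarks

Unique integrability is a local property of the bundle. Theorem B therefore shows that dynamical coherence descends from iterates and covers.

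**Corollary 7.1.** *Let $f$ be a partially hyperbolic diffeomorphism of a closed 3-manifold whose fundamental group is not virtually solvable. The following are equivalent:*

1. *$f$ is dynamically coherent;*
2. *some lift of a positive iterate of $f$ to a finite cover is dynamically coherent;*
3. *$E^c$ is uniquely integrable.*

*Proof.* Clearly (1) implies (2), and Theorem B shows that (2) implies (3). Assume (3). The local stable saturation of a center arc is a surface tangent to $E^{cs}$ [BI, Proposition 3.1]. By uniqueness, it contains the local center curve through each of its points. These surfaces therefore form an invariant foliation. The same holds for unstable saturations. ∎

The exceptional set in Theorem B is needed, by the coherent example of [HHU]. Coherence is needed too, since the incoherent examples of [BGHP] live on manifolds where $\mathcal T$ is empty. Our arguments use planar leaves of codimension one throughout, and we make no claim in higher dimensions.

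## Appendix A. Manifolds with solvable fundamental group

The ideas here are those of [Po, HP1, HP2]. We give a proof because we need uniqueness among branching foliations.

**Proposition A.1.** *In the torus-free case with $\pi_1(M)$ virtually solvable, there is only one invariant $cs$-branching foliation.*

After a finite cover, $M$ is a torus bundle. We may assume that either $\Gamma=\pi_1(M)$ is nilpotent, or the monodromy has positive eigenvalues $\lambda^{\pm1}\ne1$.

We use Plante's description of transversely oriented foliations of $M$ without compact leaves ([Pl1, Pl2]; see [HP2, Appendix B] for $C^0$ foliations). The lifted leaf space is a line. A continuous monotone map $\sigma$ semiconjugates the action of $\Gamma$ on it to an affine action $\rho$ whose translations are dense. In the nilpotent case $\rho$ consists of translations. In the other case it is nonabelian, and the monodromy acts with slope $\lambda$ or $\lambda^{-1}$. In both cases the stabilizers of points are trivial or cyclic.

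*Proof.* Fix a lift $g$ of an iterate of $f$. In the non-nilpotent case $\operatorname{Out}(\Gamma)$ is finite, so we can choose $g$ to commute with $\Gamma$. Let $\mathcal W$ be an invariant $cs$-branching foliation, with associated $\sigma$ and $\rho$.

If $\sigma$ were not injective, there would be an exceptional minimal set made of planes and cylinders. In a leaf space which is a line, a boundary leaf can face only one leaf. This contradicts Proposition 3.1(2), so $\sigma$ identifies the leaf space with $\mathbb R$.

The action of $g$ on this line normalizes a dense group of translations. It is therefore affine, with some slope $\kappa>0$. In the non-nilpotent case it commutes with $\rho$, so it is the identity.

Write $\rho'(\gamma)$ for the slope of $\rho(\gamma)$. Choose a positive continuous function $w$ on $\widetilde M$ with $w\circ\gamma=\rho'(\gamma)\,w$ for all $\gamma\in\Gamma$. For an unstable arc $J$, let $m(J)$ be the length of the interval of leaves meeting its interior. Compactness of $M$ gives $C>0$ such that, for every $x$:

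- the leaves through $x$ form an interval of length at most $Cw(x)$;
- a unit unstable arc $J$ starting at $x$ satisfies $C^{-1}w(x)\le m(J)\le Cw(x)$.

There are arcs $J$ starting at $x$ with $m(J)$ arbitrarily small. Their iterates eventually have length at least one, and $m(g^nJ)=\kappa^nm(J)$. It follows that
$$\kappa^{-n}w(g^nx)\longrightarrow0\quad\text{for every }x.\tag{A.1}$$
By the first estimate, only one leaf passes through $x$. Thus $\sigma$ is a continuous function on $\widetilde M$ whose level sets are the leaves.

Cutting $g^nJ$ into unit arcs, we also get, for a fixed unit arc $J$,
$$\int_{g^nJ}w\asymp\kappa^n,\tag{A.2}$$
where $\asymp$ means that the ratio is bounded away from zero and infinity.

Now take two invariant branching foliations, with data $\sigma_i,\rho_i,\kappa_i,w_i$ for $i=1,2$. We claim that, after an affine change of coordinates, $\rho_1=\rho_2$ and $g$ acts on both lines by the same linear map.

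In the nilpotent case take $w_i=1$. Then (A.2) gives $\kappa_1=\kappa_2>1$. The translation homomorphisms are eigenvectors for this eigenvalue in $H^1(M;\mathbb R)$. An eigenvalue greater than one of an invertible integer matrix of size at most three is simple, so they are proportional. Rescale to make them equal, and put the origin of each line at the fixed point of $g$.

In the non-nilpotent case $\kappa_1=\kappa_2=1$. If the two slope characters were inverse to each other, we could take $w_2=1/w_1$. Then $w_1+w_2\ge2$, and (A.2) would bound the length of $g^nJ$. So the characters agree. Two nonabelian affine actions of $\Gamma$ with the same slope character are affinely conjugate. This proves the claim.

Write $\kappa$ for the common slope and $w=w_1$. The difference $D=\sigma_1-\sigma_2$ satisfies $D\circ\gamma=\rho_1'(\gamma)D$, so $|D|/w$ is bounded. It also satisfies $D\circ g=\kappa D$. By (A.1) it vanishes, and the two branching foliations coincide. ∎
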